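\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ball}{\mathcal{B}}
\newcommand{\Shell}{\mathcal{S}}
\newcommand{\Zs}{\mathcal{Z}}
\newcommand{\Es}{\mathcal{E}}
\newcommand{\Ks}{\mathcal{K}}
\newcommand{\Rthree}{{}^{(3)}\!R}
\newcommand{\Rfour}{{}^{(4)}\!R}

\begin{document}

\title{Rigidly Rotating Elastic Stars:\\ Sources for the Kerr metric and for other stationary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Karlovini and Samuelsson found static spherical stars with a causal elastic equation of state, the stiff ultrarigid one, and asked for rigidly rotating solutions. We prove that such solutions exist and that their exterior can be exactly the Kerr metric. Each of their constant density stars can be set into rigid rotation with a Kerr exterior and an unchanged equation of state. More generally, for every $C<4/9$ there is an $\epsilon_C>0$ such that the Kerr region $r\geq R$ is the exterior of a stiff ultrarigid star whenever $0<M\leq CR$ and $|a|\leq\epsilon_CR$. Hence every Kerr metric of positive mass, whatever the value of $a/M$, has a regular, causal, rigidly rotating source without surface layers. The constant $4/9$ is optimal. To reach it we derive a new family of exact static solutions in terms of Lane--Emden functions. We also determine which static or stationary axisymmetric vacuum fields are the far fields of elastic stars: the mass must be positive, and the field must either be static or have nonzero angular momentum. This last result holds, up to an overall scale, for every isotropic solid with a stress-free state and positive moduli. The stability of the rotating stars is not addressed.
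\end{abstract}

\centerline{PACS: 04.40.Dg, 04.20.Ex, 04.20.Jb}

\section{Introduction}

It has proved difficult to find a star whose exterior field is the Kerr metric. Regular interiors can be produced by choosing a metric and reading off its stress-energy tensor. This approach goes back to Hernandez \cite{hernandez}, and Hern\'andez-Pastora and Herrera \cite{hph} have used it to obtain smoothly matched sources which satisfy energy conditions in a range of parameters. Such sources come without an equation of state, so they have no dynamics and no wave speeds. Other proposals include thin shells \cite{dlci} and Magli's elastic interiors of Kerr--Schild type \cite{magli}. For rigidly rotating polytropes, an approximate calculation indicates that the Kerr multipole moments cannot be attained \cite{mmr}.

Elastic matter \cite{cq,ksI} offers more room. Karlovini and Samuelsson \cite{ksIII} introduced the \emph{stiff ultrarigid equation of state} (SUREOS), which is causal in all states, and reduced the search for rigid motion solutions to a search for spacetimes of constant Ricci scalar. They found a family of static spherically symmetric (SSS) stars of constant density. These reach the compactness $M/R\approx0.4096$ and were found numerically to be radially stable up to $M/R\approx0.3408$. Rigidly rotating solutions were left as an open problem. Alho, Nat\'ario, Pani and Raposo \cite{anpr} have since raised the two numbers to about $0.462$ and $0.389$ by numerical integration with other equations of state, still without rotation. For rotating elastic bodies the closest result known to us is the existence theorem of Andersson, Beig and Schmidt \cite{abs}. It starts from a given stress-free body, requires both gravity and rotation to be weak, and does not allow the exterior field to be prescribed.

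Here we construct rotating elastic stars, in strong fields as well as weak, whose exterior is prescribed exactly. To our knowledge they include the first regular Kerr sources governed by a causal equation of state which is specified in advance. By a \emph{far field} we mean a smooth $t$-independent vacuum metric, defined for large $|x|$, with
\begin{equation}\label{far}
\begin{gathered}
g_{tt}=-1+\frac{2M}{|x|}+O(|x|^{-2}),\qquad
g_{ij}=\Bigl(1+\frac{2M}{|x|}\Bigr)\delta_{ij}+O(|x|^{-2}),\\
g_{ti}=-\frac{2J\sigma_i}{|x|^3}+O(|x|^{-3}),\qquad \sigma=x^1dx^2-x^2dx^1,
\end{gathered}
\end{equation}
where each derivative improves the remainders by one power. This is the standard asymptotic form \cite{bs}. We require the field to be either \emph{static}, $g_{ti}=0$, with no further symmetry, or \emph{axisymmetric}, by which we mean invariant under rotations about the $x^3$-axis and under $(t,\phi)\to(-t,-\phi)$. Fix any integer $m\geq4$. We use the word \emph{star} for a solution of the Einstein equations on $\mathbb R\times\mathbb R^3$ which meets the following criteria.
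\begin{itemize}
\item The metric is $t$-independent and is static or axisymmetric. The slices of constant $t$ are spacelike, and near infinity the metric is a far field.
\item Elastic matter fills a ball, outside which there is vacuum. Its four-velocity is parallel to $\partial_t+\Omega\,\partial_\phi$ for a constant $\Omega$, which is zero in the static case.
\item The metric is $C^m$ up to the surface from both sides and $C^1$ across it. Thus the centre is regular, there is no surface layer, and the surface is free of traction.
\item The dominant and strong energy conditions hold strictly in the matter: $\rho>|p_\mu|$ and $\rho+p_1+p_2+p_3>0$.
\end{itemize}
As in \cite{ksIII}, the material space metric is determined along with the solution and is in general curved. In other words, the stars are prestressed.

In sections \ref{sec:eos} and \ref{sec:rigid} we describe the matter and formulate the matching problem. In section \ref{sec:spin} we show that static SUREOS stars can be set into rotation. Here $B$ is the bag constant of the SUREOS and $r$ is the Boyer--Lindquist radius.

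\begin{theorem}\label{thm:spin}
Consider an SSS SUREOS star with $B>0$, smooth up to its surface, of mass $M_0$ and radius $R_0>9M_0/4$. For all $(M,R,a)$ near $(M_0,R_0,0)$, the region $r\geq R$ of the Kerr metric with parameters $M$ and $a$ is the exterior of a star with the same equation of state. These stars depend smoothly on the parameters and reduce to the given star at $(M_0,R_0,0)$.
\end{theorem}

This applies to every constant density star of \cite{ksIII} with $B>0$, including the ultracompact ones on the stable branch.

In section \ref{sec:lane} we present exact SSS SUREOS stars of every compactness in the interval $(0,4/9)$. In section \ref{sec:weak} we treat weak fields, where the linearised problem degenerates and a separate argument is needed. Together these results give Kerr sources uniformly in the compactness.

\begin{theorem}\label{thm:kerr}
For every $C<4/9$ there is an $\epsilon_C>0$ with the following property. If $0<M\leq CR$ and $|a|\leq\epsilon_CR$, then the Kerr region $r\geq R$ is the exterior of a SUREOS star with some $B>0$ and with positive principal pressures at the centre. In particular, every Kerr metric with $M>0$ has such a source. The statement is false for $C>4/9$.
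\end{theorem}

The weak field argument is restricted neither to the Kerr metric nor to the SUREOS. We call a homogeneous isotropic elastic material an \emph{ordinary solid} if it has an unsheared stress-free state in which the energy density, the bulk modulus and the shear modulus are positive. The SUREOS with $B>0$ is an example.

\begin{theorem}\label{thm:all}
Let $\rho(n_1,n_2,n_3)$ be the equation of state of an ordinary solid. A far field coincides near infinity with the field of a star whose equation of state is a positive constant multiple of $\rho$ if and only if $M>0$ and either $J\neq0$ or the field is static near infinity. The surface can then be taken to be a coordinate sphere of any sufficiently large radius.
\end{theorem}

Multiplying $\rho$ by a constant leaves all wave speeds unchanged and amounts to a change of the unit of length. The proofs of theorems \ref{thm:kerr} and \ref{thm:all} are completed in section \ref{sec:ext}. A lemma on the linearised equations is proved in the appendix.

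Our method is modelled on the gluing constructions for initial data of Corvino \cite{corvino}, Corvino and Schoen \cite{cs} and Chru\'sciel and Delay \cite{cd}. There an underdetermined equation is solved up to a finite dimensional obstruction, which is then removed by adjusting parameters. The additional difficulty here is to keep the motion rigid. We use geometrical units, with $\kappa=8\pi$. All constants may depend on $m$.

\section{The equations of state}\label{sec:eos}

Let $u^a$ be the four-velocity, $h_{ab}=g_{ab}+u_au_b$, and let $k_{ab}$ be the pullback of the material space metric, with eigenvalues $n_\mu^2$ relative to $h_{ab}$. The energy density is a smooth isotropic function of $k^a{}_b$, and
\begin{equation}
T_{ab}=\rho\,u_au_b+p_{ab},\qquad p_\mu=n_\mu\frac{\partial\rho}{\partial n_\mu}-\rho ,
\end{equation}
where the principal pressures $p_\mu$ are the eigenvalues of $p^a{}_b$. The SUREOS is
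\begin{equation}
\rho=A\left[(n_1n_2)^2+(n_2n_3)^2+(n_3n_1)^2\right]+B,
\end{equation}
and we always take $A,B>0$. We need two facts from \cite{ksIII}. First, in every state and every direction one wave speed equals that of light, while the other two are real and smaller. Second, a pair $(\rho,p_{ab})$ arises from a positive definite $k_{ab}$ if and only if
\begin{equation}\label{sureos}
\rho=\tr p+4B\quad\text{and}\quad \Theta_{ab}:=(\rho-2B)h_{ab}-p_{ab}\ \text{ is positive definite}.
\end{equation}
In that case $k=(\det\Theta/2A)^{1/2}\,\Theta^{-1}$. In terms of the eigenvalues of $\Theta$ we have $\rho-p_\mu=\Theta_\mu+2B$ and $\rho+p_1=\Theta_2+\Theta_3$, together with its permutations. The dominant energy condition is therefore automatic, and the strong one reduces to $\rho>2B$.

For any ordinary solid the map $k^a{}_b\mapsto p^a{}_b$ has an invertible derivative at the stress-free state, because both moduli are nonzero. Near that state $k$ is thus a smooth isotropic function of $p$, and so is $\rho$:
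\begin{equation}\label{ordinary}
\rho=\rho_0+c\tr p+O(|p|^2),\qquad c=\frac{\rho_0}{3K}>0 .
\end{equation}
Here $\rho_0$ and $K$ are the energy density and bulk modulus of the stress-free state. For the SUREOS, $\rho_0=4B$, $c=1$ and there is no remainder. In all cases the equation of state imposes one scalar equation on $(\rho,p_{ab})$, together with open conditions.

\section{Rigid rotation with a prescribed exterior}\label{sec:rigid}

In coordinates which corotate with the matter we write the metric as
\begin{equation}\label{metric}
g=-f^2(dt-a\zeta)^2+h,
\end{equation}
where the function $f>0$, the one-form $\zeta$ and the three-metric $h$ do not depend on $t$. The constant $a$ will be the Kerr parameter. Factoring it out keeps the equations regular as the rotation is switched off. The vector $u=f^{-1}\partial_t$ is an eigenvector of the Ricci tensor precisely when $af^3{*d\zeta}$ is closed, $*$ being the Hodge operator of $h$ \cite{exact}. We therefore adjoin a potential $\omega$, call $X=(f,h,\zeta,\omega)$ a \emph{configuration}, and impose the twist equation
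\begin{equation}\label{twist}
E(X):=d\zeta-f^{-3}{*d\omega}=0 .
\end{equation}
The remaining Einstein equations are \cite{ksIII,exact}
\begin{align}
\kappa\rho&=\tfrac12\Rthree+\tfrac34a^2f^{-4}|D\omega|^2,\label{rho}\\
\kappa p_{ab}&={}^{(3)}G_{ab}+f^{-1}(h_{ab}\Delta f-D_aD_bf)
+\tfrac14a^2f^{-4}\bigl(|D\omega|^2h_{ab}-2D_a\omega D_b\omega\bigr),\label{p}
\end{align}
where $D$ and $\Delta$ belong to $h$. We regard these as definitions of $\rho$ and $p$ for any $X$ and $a$. For $a=0$ they give
\begin{equation}\label{Sc}
\kappa(\rho-c\tr p)=S_c(X):=\tfrac12(1+c)\Rthree-2c\,f^{-1}\Delta f .
\end{equation}

Suppose that eq.\ \eqref{twist} holds and that $(\rho,p)$ obeys the conditions of section \ref{sec:eos}. The resulting $k_{ab}$ is $t$-independent and orthogonal to $u^a$, so it is the pullback of a metric on the space of flow lines. We then have a solution of the Einstein equations with elastic source, and the equations of motion of the matter follow from the Bianchi identity. This is the recipe of \cite{ksIII}. For the SUREOS the scalar equation is $\Rfour=4\kappa B$.

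\subsection{Exterior data}

Let $\Ball$ be the ball $|x|\leq1$ and $\Shell$ the shell $\frac12\leq|x|\leq2$. Given an axisymmetric vacuum metric, we pass to coordinates rotating with angular velocity
\begin{equation}
\Omega=wa
\end{equation}
and write the metric on $\Shell$ in the form \eqref{metric}. Since $\Shell$ is simply connected, the vacuum equations provide an $\omega$ satisfying eq.\ \eqref{twist}. We normalise it to have zero mean on $|x|=1$ and denote the resulting configuration by $Y$.

We say that two fields \emph{match} if their values and first derivatives agree on $|x|=1$. If a configuration on $\Ball$ matches $Y$, the two metrics join to a $C^1$ metric. The normal components of the Einstein tensor are then continuous, so the traction vanishes. Throughout, $\chi$ is a smooth radial function which vanishes for $|x|\leq\frac34$ and equals one near $|x|=1$.

For the Kerr metric we replace the Boyer--Lindquist coordinates by $x^i$, where
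\begin{equation}
r=\bar r\Bigl(1+\frac{M}{2\bar r}\Bigr)^2,\qquad
x^1+ix^2=\sqrt{\frac{\bar r^2+a^2}{1+a^2}}\,\sin\theta\,e^{i\phi},\qquad x^3=\bar r\cos\theta .
\end{equation}
We choose the unit of length so that $r=R$ is the sphere $|x|=1$. Then $R=(1+M/2)^2$, and $M/R$ increases from $0$ to $4/9$ as $M$ goes from $0$ to $1$. For $0\leq M<1$ and small $a$ we obtain data $Y(M,a,w)$ on $\Shell$. They are smooth in all variables, also at $a=0$, because the corotating components $g_{ti}=af^2\zeta_i$ vanish there. For $M=0$ the metric is flat and has constant components in the nonrotating coordinates, so $Y(0,a,w)$ extends to $|x|\leq2$.

We shall use two symmetry groups. The \emph{axial group} consists of the orthogonal maps which fix $x^3$. The \emph{equatorial group} is obtained by adding $x^3\to-x^3$. A configuration is \emph{symmetric} if $f$ and $h$ are invariant while $\zeta$ and $\omega$ transform like $\sigma$ and $x^3$. The equations respect these symmetries, and a symmetric configuration gives an axisymmetric spacetime. The Kerr data are symmetric under the equatorial group.

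\subsection{Spherical configurations}

Let $h=dl^2+r^2(d\theta^2+\sin^2\!\theta\,d\phi^2)$, with $r$ and $f$ functions of $l$, and put
\begin{equation}\label{ansatz}
\zeta=\alpha(l)\sin^2\!\theta\,d\phi,\qquad \omega=\beta(l)\cos\theta,\qquad \varpi=f^2\alpha/r^2 .
\end{equation}
The twist equation becomes
\begin{equation}\label{ab}
\alpha'=f^{-3}\beta,\qquad \beta'=2f^3\alpha/r^2 .
\end{equation}
Given the first of these equations, the second is equivalent to Hartle's frame dragging equation \cite{hartle},
\begin{equation}\label{hartle}
\bigl(r^4\varpi'/f\bigr)'=2\kappa(\rho+p_t)\,r^4\varpi/f .
\end{equation}
Here $\rho$ and the tangential pressure $p_t$ are those of the static metric, for which $\kappa r^2(\rho+p_t)=1-r'^2-rr''+(r^2f''+rr'f')/f$. The data $Y(M,0,w)$ are of this type. Their $f$ and $h$ are those of the Schwarzschild metric in isotropic coordinates, and $\varpi=w-2M/r^3$.

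\begin{lemma}\label{lem:drag}
Let $f$ and $h$ be smooth and spherically symmetric on $\Ball$, with $\rho+p_t>0$, and let them match the isotropic Schwarzschild metric of mass $M\in(0,1)$. Then there are a number $w>0$ and smooth fields $\zeta,\omega$ of the form \eqref{ansatz} such that $X=(f,h,\zeta,\omega)$ satisfies the twist equation, matches $Y(M,0,w)$ and has $d\omega\neq0$ everywhere. They depend smoothly on any parameters in $f$ and $h$.
\end{lemma}

\begin{proof}
Let $\omega$ solve $D^a(f^{-3}D_a\omega)=0$ with boundary value $\cos\theta$. It is smooth and has the form $\beta\cos\theta$. With $\alpha=r^2\beta'/2f^3$ the one-form $\zeta$ is smooth and eqs.\ \eqref{ab} hold. The exponents for $\beta$ at the centre are $1$ and $-2$, so $\beta'(0)\neq0$. By eqs.\ \eqref{ab}, $\alpha$, $\beta$ and $\beta'$ keep a common sign for $l>0$, and the boundary value shows that it is positive. Hence $d\omega\neq0$ and $\varpi>0$, and eq.\ \eqref{hartle} gives $\varpi'>0$. Rescale $\zeta$ and $\omega$ so that $r^4\varpi'/f=6M$ at the surface, and let $w$ be the surface value of $\varpi+2M/r^3$. Then $\alpha$ and $\alpha'$ take their exterior values there. By eqs.\ \eqref{ab}, so do $\beta$ and $\beta'$.
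\end{proof}

\subsection{The linearised equations}

We write $H^j$ for the Sobolev spaces on the interior of $\Ball$. Let $\Zs$ be the space of variations $Z=(\delta f,\delta h,\delta\zeta,\delta\omega)$ with $\delta f,\delta h\in H^{m+2}$ and $\delta\zeta,\delta\omega\in H^{m+3}$ which vanish on the boundary together with their first derivatives. Let $\Es$ be the space of two-forms in $H^{m+2}$ all of whose components vanish on the boundary. Recall that $H^m$ is an algebra and that $H^{m+2}\subset C^m(\Ball)$. If a smooth $X$ matches exterior data, then $E(X+Z)\in\Es$, and $E$, $\rho$ and $p$ depend smoothly on small $Z\in\Zs$, the last two with values in $H^m$. A prime on an operator denotes its linearisation.

\begin{lemma}\label{lem:lin}
Let $X_0$ be a smooth configuration on $\Ball$ with $d\omega\neq0$ everywhere, and let $c>0$. There is a finite dimensional space $\Ks\subset C^\infty(\Ball)$ such that the linearisations at $X_0$ have the following properties.
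\begin{enumerate}
\item[(a)] $E':\Zs\to\Es$ is onto.
\item[(b)] If $z\in H^m$ and $\int\psi z\,dV_h=0$ for all $\psi\in\Ks$, there is a $Z\in\Zs$ with $E'Z=0$ and $S_c'Z=z$.
\item[(c)] If $X_0$ is symmetric, (a) and (b) hold among symmetric fields, with $\Ks$ replaced by its invariant part. For the equatorial group, an invariant $\psi\in\Ks$ is determined by $\psi(0)$.
\item[(d)] If $f=1$, $h_{ij}=\delta_{ij}$ and $\omega\propto x^3$, then $\Ks$ is spanned by $1$, $x^1$, $x^2$, $x^3$, $x^1x^3$ and $x^2x^3$.
\end{enumerate}
\end{lemma}

The idea of the proof, which is given in the appendix, is that for fixed $\zeta$ and $\omega$ the twist equation is an algebraic condition on $f$ and $h$. It leaves enough freedom to control the scalar equation.

\section{Setting a static star into rotation}\label{sec:spin}

We now prove theorem \ref{thm:spin}, working with fields symmetric under the equatorial group. Write the given star in isotropic coordinates on $\Ball$, so that $0<M_0<1$, and call its bag constant $B_0$. Lemma \ref{lem:drag} extends it to a configuration $X_0$ matching $Y_0=Y(M_0,0,w_0)$. For $Z\in\Zs$ the configuration
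\begin{equation}\label{Xform}
X=X_0+\chi\,\bigl[Y(M,a,w)-Y_0\bigr]+Z
\end{equation}
matches $Y(M,a,w)$. We have to solve
\begin{equation}
\Phi(Z,w;M,a,B):=\bigl(E(X),\ \kappa(\rho-\tr p-4B)\bigr)=0
\end{equation}
in $\Es\times H^m$. The map $\Phi$ is smooth and vanishes at $(0,w_0;M_0,0,B_0)$. We claim that its derivative with respect to $(Z,w)$ is onto at this point.

By lemma \ref{lem:lin}(a) it suffices to reach all pairs $(0,z)$. By parts (b) and (c), with $c=1$, either all of them are reached already, or there is a smooth function $\psi$ with $\psi(0)\neq0$ such that all pairs with $\int\psi z\,dV_h=0$ are reached. In the second case we need one more direction.

Put $\psi=fv$. Since $S_1=\Rfour$, a static variation $\delta g$ supported in the interior of $\Ball$ gives
\begin{equation}\label{adj4}
\int\psi\,S_1'(\delta f,\delta h)\,dV_h=\int\bigl(\nabla^a\nabla^bv-g^{ab}\Box v-vR^{ab}\bigr)\delta g_{ab}\,f\,dV_h .
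\end{equation}
Suppose that this vanished for all smooth spherically symmetric variations. The bracket would then vanish with $v$ replaced by its spherical mean $\bar v$. Eliminating $\Box\bar v$ by taking the trace, we would have $\nabla_a\nabla_b\bar v=(R_{ab}-\frac13\Rfour\,g_{ab})\bar v$. Now $R_{ab}u^au^b=\kappa(\rho-2B_0)$ and $\Rfour=4\kappa B_0$, so contraction with $u^au^b$ yields
\begin{equation}
-f^{-1}D^af\,D_a\bar v=\kappa\bigl(\rho-\tfrac23B_0\bigr)\bar v .
\end{equation}
At the centre the left hand side is zero, while $\rho>2B_0$ and $\bar v(0)=v(0)\neq0$. This is a contradiction.

Choose, then, a spherically symmetric variation for which \eqref{adj4} is nonzero, and apply lemma \ref{lem:drag} to $(f+\tau\,\delta f,\,h+\tau\,\delta h)$ for small $\tau$. We obtain solutions of the twist equation which match $Y(M_0,0,w(\tau))$, and which therefore have the form \eqref{Xform} with some $Z(\tau)\in\Zs$. Differentiating at $\tau=0$ shows that $(0,S_1'(\delta f,\delta h))$ lies in the range. This proves the claim. Since $M/w=J/\Omega$, what we have done is to let the moment of inertia adjust.

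The implicit function theorem, applied on a complement of the kernel, now gives a solution $(Z,w)$ depending smoothly on $(M,a,B)$. The conditions $\Theta>0$ and $\rho>2B$ persist by continuity. So do the spacelike character of the slices and, if the static star has it, the positivity of the central pressures. Finally, varying $(M,R,a)$ with the physical bag constant held fixed corresponds to varying $(M,a,B)$ in our units. This proves theorem \ref{thm:spin}. Note that $\Omega=wa$ is nonzero when $a$ is.

\section{Exact SSS solutions of every compactness below 4/9}\label{sec:lane}

For $0<\lambda<1$ define
\begin{equation}
\gamma=\frac{3+\lambda^2}{4\lambda},\qquad \nu=1+\frac{1+\lambda}{\gamma},\qquad \ell^2=\frac{\lambda}{2\gamma\kappa B},
\end{equation}
so that $1<\nu<3$. A static metric with $f=e^U$ and $h_{ij}=e^{-(1+\lambda)U}\delta_{ij}$ has
\begin{equation}
\Rfour=2\lambda\,e^{(1+\lambda)U}\bigl(\partial_i\partial_iU-\gamma\,\partial_iU\,\partial_iU\bigr).
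\end{equation}
With $y=e^{-\gamma U}$ and $|x|=\ell\xi$, the equation $\Rfour=4\kappa B$ becomes the Lane--Emden equation
\begin{equation}
\frac{d^2y}{d\xi^2}+\frac2\xi\frac{dy}{d\xi}+y^\nu=0 .
\end{equation}
We take the regular solution with $y(0)=1$. Since $\nu<5$, it decreases to a simple zero at a finite value of $\xi$ \cite{chandra}. The metric is
\begin{equation}\label{LE}
ds^2=-f_0^2\,y^{-2/\gamma}dt^2+\ell^2y^{\nu-1}\bigl[d\xi^2+\xi^2(d\theta^2+\sin^2\!\theta\,d\phi^2)\bigr],
\end{equation}
where the constant $f_0$ is fixed by the matching.

Let a dot denote $\xi\,d/d\xi=r\,d/dl$, where $r=\ell\xi y^{(\nu-1)/2}$ is the area radius, and put
\begin{equation}
s=\frac{\dot f}{f}=-\frac{\dot y}{\gamma y},\qquad q=\frac{dr}{dl}=1-\tfrac12(1+\lambda)s .
\end{equation}
The function $s$ starts as $\xi^2/3\gamma$, is positive, and tends to infinity at the zero of $y$. The Einstein equations give
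\begin{align}
\kappa r^2p_r&=q^2+2qs-1=s\bigl[1-\lambda-\tfrac14(1+\lambda)(3-\lambda)s\bigr],\label{pr}\\
\kappa r^2(\rho-2B)&=r^2f^{-1}\Delta f=\dot s+qs+s^2,\label{sec}\\
\kappa r^2\Theta_r&=\dot s+\lambda s+\tfrac14(5-\lambda^2)s^2,\label{thr}
\end{align}
and $\Theta_t=\frac12(\rho+p_r)$. By eq.\ \eqref{pr} the radial pressure is positive at the centre and remains so until $s$ first reaches $4(1-\lambda)/[(1+\lambda)(3-\lambda)]$. This is the surface. There $q$ takes its smallest value, $(1+\lambda)/(3-\lambda)>0$, and the metric can be joined to a Schwarzschild exterior with $1-2M/R=q^2$. Thus
\begin{equation}
\frac MR=\frac{4(1-\lambda)}{(3-\lambda)^2},
\end{equation}
which decreases from $4/9$ to $0$ as $\lambda$ goes from $0$ to $1$.

It remains to check the inequalities. The Lane--Emden equation implies
\begin{equation}
\dot s=\gamma s^2-s+\frac{r^2}{\gamma\ell^2},\qquad
\ddot s=(2\gamma s-1)\dot s+\frac{2qr^2}{\gamma\ell^2}.
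\end{equation}
Near the centre $\dot s>0$. At a first zero of $\dot s$ in the star we would have $\ddot s>0$, which is impossible. Hence $\dot s>0$ up to the surface, and eqs.\ \eqref{pr}--\eqref{thr} show that $\rho-2B$, $\Theta_r$ and $\Theta_t$ are positive. This includes the centre, where $s/r^2$ and $\dot s/r^2$ have positive limits. The metric \eqref{LE} therefore describes a SUREOS star with positive central pressure, to which theorem \ref{thm:spin} applies.

\section{Stars with weak fields}\label{sec:weak}

As $M\to0$ all components of $T_{ab}$ tend to zero, so we must control the errors relative to $M$. Put $\hat\rho=\kappa\rho/M$ and $\hat p=\kappa p/M$, with components taken in the orthonormalised coordinate frame. Multiply the equation of state by the constant which makes $\kappa\rho_0=6bM$, where $b$ is an unknown number near one. The relation \eqref{ordinary} then reads
\begin{equation}\label{scaled}
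\hat\rho=b\,F(\hat p/b),\qquad F(p)=6+c\tr p+O(|p|^2),
\end{equation}
with a function $F$ that depends on neither $M$ nor $b$. For the SUREOS, $F(p)=6+\tr p$.

\subsection{The first order solution}

Let $\eta=1$ for the SUREOS and $\eta=0$ for any other ordinary solid, and fix $w=15/(6-\eta)$. We expand around the flat configuration
\begin{equation}
X_0=Y(0,0,w)=(1,\ \delta_{ij},\ w\sigma,\ 2wx^3).
\end{equation}
The first order exterior field $Y_1=\partial_MY(0,0,w)$ has $\delta f=-1/|x|$, $\delta h_{ij}=2\delta_{ij}/|x|$ and $\delta\varpi=-2/|x|^3$. On $\Ball$ we take
\begin{equation}
\delta f=U+2P,\qquad \delta h_{ij}=-2(U+P)\delta_{ij},\qquad
U=\tfrac12(|x|^2-3),\qquad P=-\tfrac18\eta\,(1-|x|^2)^2 .
\end{equation}
Linearising eqs.\ \eqref{rho} and \eqref{p} at $a=0$ gives
\begin{equation}\label{first}
\hat\rho=6+\eta(3-5|x|^2),\qquad \hat p_r=\eta(1-|x|^2),\qquad \hat p_t=\eta(1-2|x|^2),
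\end{equation}
which satisfy eq.\ \eqref{scaled} with $b=1$ in both cases. The linearisation of eq.\ \eqref{hartle} is solved by
\begin{equation}
\delta\varpi'=2w\bigl[\tfrac15(6+4\eta)|x|-\eta|x|^3\bigr],\qquad \delta\varpi|_{|x|=1}=-2,
\end{equation}
and our choice of $w$ makes $\delta\varpi'=6$ at the surface. Through eq.\ \eqref{ansatz} and $\beta=f^3\alpha'$ these fields define a smooth variation $X_1$ which matches $Y_1$ and satisfies $E'X_1=0$.

For the SUREOS the first order values of $\Theta_r$, $\Theta_t$ and $\rho-2B$, in units of $M/\kappa$, are $5-4|x|^2$, $5-3|x|^2$ and $6-5|x|^2$. All are at least one, and the central pressure is one. For other solids eq.\ \eqref{first} describes the stress-free state. In either case all the open conditions on the matter hold when $(\hat\rho,\hat p)$ is uniformly close to \eqref{first} and $b$ is close to one.

\subsection{Correction to an exact solution}

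\begin{lemma}\label{lem:weak}
The following holds for all sufficiently small $\epsilon$. Let $0<M\leq\epsilon$ and $|a|\leq\epsilon$. Let $W$ on $|x|\leq2$ and $Y$ on $\Shell$ be smooth symmetric solutions of the twist equation whose metrics \eqref{metric} are flat and vacuum, respectively. Assume that, in the $C^{m+4}$ norm,
\begin{equation}\label{hyp}
\|W-X_0\|\leq\epsilon,\qquad \|Y-W-MY_1\|\leq\epsilon M .
\end{equation}
Then there is a point $d=O(\epsilon)$, fixed by the symmetry group, such that the unit ball centred at $d$ carries an axisymmetric solution of eqs.\ \eqref{twist} and \eqref{scaled} which matches $Y$ on its boundary. It has $b=1+O(\epsilon)$, and $(\hat\rho,\hat p)$ differs from \eqref{first} by $O(\epsilon)$. The same holds for static data without symmetry, with $a=0$ and with $\zeta$, $\omega$ and all symmetry conditions omitted.
\end{lemma}

\begin{proof}
For $|d|\leq\frac14$ fixed by the group, put $W_d(x)=W(x+d)$ and $Y_d(x)=Y(x+d)$. The same translation changes $X_0$ only by a constant in $\omega$. We subtract this constant from the potentials of $W_d$ and $Y_d$, so that $W_d=X_0+O(\epsilon)$ on $\Ball$. We seek a solution of the form
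\begin{equation}
X=W_d+M(V_d+Z),\qquad V_d=X_1+\chi\,\bigl[M^{-1}(Y_d-W_d)-Y_1\bigr],\qquad Z\in\Zs .
\end{equation}
This matches $Y_d$, and $V_d=X_1+O(\epsilon+|d|)$ by \eqref{hyp}. We first allow an error $\Lambda\cdot x$, where $\Lambda$ is a vector fixed by the group, and solve
\begin{equation}
\Psi(Z,b,\Lambda):=\bigl(M^{-1}E(X),\ \hat\rho-bF(\hat p/b)-\Lambda\cdot x\bigr)=0 .
\end{equation}

Each of the operators $E$, $\kappa\rho$ and $\kappa p$ vanishes at $W_d$. If $Q$ is one of them, then
\begin{equation}\label{taylor}
M^{-1}Q(W_d+MV)=\int_0^1Q'|_{W_d+\tau MV}\,V\,d\tau=Q'|_{X_0,\,a=0}\,V+O(\epsilon).
\end{equation}
This holds uniformly for bounded $V$, and so does the estimate obtained by differentiating in $V$. Therefore $\Psi(0,1,0)=O(\epsilon+|d|)$. Moreover, when $\epsilon$, $d$ and the distance from $(0,1,0)$ are small, the derivative of $\Psi$ is close to the fixed operator
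\begin{equation}\label{fixed}
(Z,\delta b,\Lambda)\mapsto\bigl(E'Z,\ S_c'Z-6\,\delta b-\Lambda\cdot x\bigr).
\end{equation}

This operator is onto by lemma \ref{lem:lin}, since the invariant functions in $\Ks$ are just the invariant affine functions. In the static case without symmetry we must also account for $x^1x^3$ and $x^2x^3$. There the first component of $\Psi$ is absent, and
\begin{equation}\label{flatS}
S_c'Z=\tfrac12(1+c)\bigl(\partial_i\partial_j\delta h_{ij}-\partial_i\partial_i\delta h_{jj}\bigr)-2c\,\partial_i\partial_i\delta f .
\end{equation}
Compactly supported variations $\delta h_{13}$ and $\delta h_{23}$ with nonzero integrals supply the two missing directions.

Let $I$ be a bounded right inverse of \eqref{fixed}. The map $z\mapsto z-\Psi((0,1,0)+Iz)$ is a contraction of a fixed small ball. Its fixed point gives a solution which is continuous in $d$ and has $(Z,b-1,\Lambda)=O(\epsilon+|d|)$.

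It remains to choose $d$ so that $\Lambda=0$. The remainder in $F$ is absent for the SUREOS, while for other solids $\hat p=O(\epsilon+|d|)$. Hence eq.\ \eqref{taylor} gives
\begin{equation}\label{moment}
6b+\Lambda\cdot x=S_c'(V_d+Z)+O(\epsilon+|d|^2).
\end{equation}
We multiply by $x$ and integrate over $\Ball$. By eq.\ \eqref{flatS}, $\int x\,S_c'V$ depends only on the values and first derivatives of $V$ on the boundary. For $V_d+Z$ these are, up to $O(\epsilon)$, those of $Y_1(x+d)$. We may therefore evaluate the integral using $\delta f=\tilde U(x+d)$ and $\delta h_{ij}=-2\tilde U(x+d)\delta_{ij}$, where $\tilde U$ is smooth, radial, and equal to $-1/|x|$ for $|x|\geq\frac12$. For this variation $S_c'$ equals $2\,\partial_i\partial_i\tilde U(x+d)$, whose first moment is $-8\pi d$. The first moment of the left hand side of eq.\ \eqref{moment} is $4\pi\Lambda/15$. Thus
\begin{equation}
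\Lambda=-30\,d+O(\epsilon+|d|^2).
\end{equation}
For a suitable constant $C_1$ and small $\epsilon$, the continuous map $d\mapsto d+\Lambda/30$ takes the set of admissible $d$ with $|d|\leq C_1\epsilon$ into itself. By Brouwer's theorem it has a fixed point, and there $\Lambda=0$.
\end{proof}

\section{Which exterior fields have elastic sources}\label{sec:ext}

\subsection{Necessary conditions}

The arguments of this subsection are familiar from the theory of rotating fluids (see \cite{hw}). The metric of an axisymmetric star has the form
\begin{equation}
g=-N^2dt^2+\varrho^2\bigl[d\phi-(\Omega-\varpi)dt\bigr]^2+g_2 ,
\end{equation}
where $g_2$ is a metric on the meridional planes and $\varpi$ now denotes the angular velocity of the matter relative to the normal observers $n^a$. Let $\mathcal D$ be the connection of a slice of constant $t$ and $K_{ij}$ its extrinsic curvature, which is trace free. Then
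\begin{equation}
\mathcal D^i\mathcal D_iN=N\bigl(K_{ij}K^{ij}+R_{ab}n^an^b\bigr).
\end{equation}
This also holds for static stars. By the strong energy condition the right hand side is nonnegative, and it is positive in the matter. Its integral is $4\pi M$, so $M>0$.

The azimuthal momentum constraint reads
\begin{equation}
\mathcal D^i\bigl(N^{-1}\varrho^2\mathcal D_i\varpi\bigr)=2\kappa(\rho+p_\phi)\Gamma^2N^{-1}\varrho^2\varpi ,
\end{equation}
where $\Gamma=-u^an_a$ and $p_\phi$ is the azimuthal principal pressure. We multiply by $\varpi$ and integrate, using $\varpi=\Omega-2J/|x|^3+O(|x|^{-4})$. The surface of the star does not contribute, since the metric is $C^1$, and we find
\begin{equation}
16\pi\Omega J=\int N^{-1}\varrho^2\bigl[\,|\mathcal D\varpi|^2+2\kappa(\rho+p_\phi)\Gamma^2\varpi^2\bigr]dV .
\end{equation}
If $J=0$, then $\varpi$ is constant and vanishes in the matter. Hence $\varpi=\Omega=0$ and the star is static. This proves the necessity part of theorem \ref{thm:all}.

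\subsection{General far fields}

Consider a far field with $M>0$ and $J\neq0$, and take a large length $L$ as the unit. The mass becomes $M/L$. We put $a=J/(ML)$ and $\Omega=wa$, with $w$ as in section \ref{sec:weak}. Let $W$ be Minkowski space in coordinates rotating with angular velocity $\Omega$, so that $W=X_0+O(L^{-2})$. In terms of the nonrotating components of the metric, the data $Y$ are
\begin{equation}
f^2=-g_{tt}-2\Omega g_{t\phi}-\Omega^2g_{\phi\phi},\qquad
\zeta_i=f^{-2}\bigl(a^{-1}g_{ti}+w\,g_{\phi i}\bigr),\qquad
h_{ij}=g_{ij}+a^2f^2\zeta_i\zeta_j ,
\end{equation}
and $\omega$ is found by integration. On $\Shell$ the remainders in \eqref{far} are $O(L^{-2})$ for $g_{tt}$ and $g_{ij}$ and $O(L^{-3})$ for $g_{ti}$. The last one is divided by $a$, a nonzero multiple of $1/L$. Hence
\begin{equation}
Y=X_0+(M/L)\,Y_1+O(L^{-2})
\end{equation}
with any number of derivatives. Lemma \ref{lem:weak} applies with the axial group and $\epsilon=O(1/L)$, and produces a star for all large $L$. For a static far field with $M>0$ we take $a=0$ and use the static version of the lemma. This completes the proof of theorem \ref{thm:all}.

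For solids other than the SUREOS the strain is $O(1/L)$. The star is therefore causal and microstable for large $L$ if the wave speeds of the stress-free state are less than one.

\subsection{The Kerr metric}

In our units, $0<M\leq CR$ means $0<M\leq M_C$ for some $M_C<1$, and $1<R<9/4$. Put $W=Y(0,a,3)$ and $Y=Y(M,a,3)$. Smoothness in the parameters gives
\begin{equation}
W-X_0=O(|a|),\qquad Y-W-MY_1=O\bigl(M(M+|a|)\bigr).
\end{equation}
We apply lemma \ref{lem:weak} with the equatorial group, for which $d=0$. It yields the required star whenever $0<M\leq\epsilon_0$ and $|a|\leq\epsilon_0$, for some $\epsilon_0>0$. For each $M_0\in[\epsilon_0,M_C]$, section \ref{sec:lane} and theorem \ref{thm:spin} yield the required star for all $(M,a)$ in a neighbourhood of $(M_0,0)$. Finitely many of these neighbourhoods cover $[\epsilon_0,M_C]\times\{0\}$. This proves the existence of $\epsilon_C$.

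To see that $4/9$ is optimal, consider any SUREOS star whose exterior is the Schwarzschild region $r\geq R$. It is static, because $J=0$. The metric $fh$ on the body has scalar curvature
\begin{equation}
f^{-1}\bigl(4\kappa B+\tfrac32|D\ln f|^2\bigr)>0 .
\end{equation}
With $q=\sqrt{1-2M/R}$, its boundary is a round sphere of radius $R\sqrt q$ and mean curvature $(1+3q^2)/(2qR\sqrt q)$.

We now use the theorem of Shi and Tam \cite{st}. It states that if a compact three-manifold has nonnegative scalar curvature and a boundary of positive Gauss and mean curvature, then the total mean curvature is at most that of the isometric image of the boundary in Euclidean space. It applies to our $C^m$ metric after a $C^2$-small smoothing which keeps the boundary metric fixed. We obtain $1+3q^2\leq4q$, so $q\geq1/3$ and $M/R\leq4/9$. For spherical interiors with $p_r\geq0$ this is a case of Andr\'easson's bound \cite{andreasson}. The proof of theorem \ref{thm:kerr} is complete.

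\section{Discussion and outlook}

The rigidly rotating SUREOS stars asked for in \cite{ksIII} exist, and the constant density stars found there are the nonrotating members of a family with exact Kerr exteriors. The matter is causal and obeys the energy conditions. Its flow has neither shear nor expansion, so viscosity would not disturb the equilibrium. For slow rotation the surface can lie anywhere outside $r=9M/4$, and hence inside the circular photon orbits. Theorem \ref{thm:all} shows further that, for rotating fields, rigid motion of a solid imposes no relation at all among the higher multipole moments, provided that the size of the body and its prestress are left free.

Several questions remain. Although the rotating stars solve the full field equations, their interiors are limits of convergent iterations and are not known in closed form. We have not computed $\epsilon_C$, so we do not know how compact a source with $|a|$ comparable to $M$ can be, or whether it can have an ergoregion. The method relies on the freedom in the material space metric and says nothing about flat ones. Finally, we have proved no stability result. The stars of theorem \ref{thm:spin} can be taken arbitrarily close to the radially stable models of \cite{ksIII}, which makes them the natural place to begin a study of their perturbations.

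\section*{Appendix}

We prove lemma \ref{lem:lin}. As usual, $H^j_0$ consists of the fields in $H^j$ whose derivatives of order less than $j$ vanish on the boundary, and $H^{-j}$ is its dual. We use two standard facts. The first is the trace theorem: the normal derivatives $\partial_n^i$, $0\leq i<j$, of a function in $H^j$ can be prescribed freely in $H^{j-i-1/2}(\partial\Ball)$. The second is the inequality of Ne\v cas, in the form given in \cite{ag}: for any integer $j$, a distribution $\psi$ with gradient in $H^{j-1}$ lies in $H^j$, and
\begin{equation}\label{necas}
\|\psi\|_j\leq \mathrm{const}\,\bigl(\|\partial\psi\|_{j-1}+\|\psi\|_{j-1}\bigr).
\end{equation}

\paragraph{The twist equation.}
Its linearisation is
\begin{equation}\label{Elin}
E'Z=d\,\delta\zeta-f^{-3}{*d\,\delta\omega}
-f^{-3}{*\Bigl[\bigl(\tfrac12\tr\delta h-3f^{-1}\delta f\bigr)d\omega-\delta h(D\omega,\cdot\,)\Bigr]} .
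\end{equation}
Let $e\in\Es$ and let $n$ be the unit conormal of the boundary. For $Z\in\Zs$ the normal derivative of $E'Z$ at the boundary is
\begin{equation}
n\wedge\partial_n^2\delta\zeta-f^{-3}(\partial_n^2\delta\omega)\,{*n}.
\end{equation}
Every two-form can be written in this way, and $\partial_ne\in H^{m+1/2}(\partial\Ball)$. By the trace theorem we can thus choose $\delta\zeta$ and $\delta\omega$, with $\delta f=\delta h=0$, so that $e-E'Z\in H^{m+2}\cap H^2_0$. Since $d\omega\neq0$, the part of \eqref{Elin} containing $\delta h$ is a pointwise surjective linear map, and it has a smooth right inverse. It removes the remainder with some $\delta h\in H^{m+2}\cap H^2_0$. This proves (a).

\paragraph{Variations which preserve rigidity.}
Choose a smooth orthonormal frame on $\Ball$ with $e_3$ parallel to $D\omega$. This is possible because $\Ball$ is contractible. For any four functions $v=(v_1,\dots,v_4)$ put $\delta\zeta=\delta\omega=0$ and
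\begin{equation}\label{class}
\delta f=v_1f,\qquad
\delta h=\begin{pmatrix}3v_1+v_2+v_3&v_4&0\\ v_4&3v_1+v_2-v_3&0\\0&0&2v_2\end{pmatrix}.
\end{equation}
Then $E'Z=0$ by eq.\ \eqref{Elin}. Write $S_c'Z=\mathcal Lv$. The second order part of $\mathcal Lv$ is
\begin{equation}
\tfrac12(1+c)\bigl(D^aD^b\delta h_{ab}-\Delta\tr\delta h\bigr)-2c\,\Delta v_1 .
\end{equation}
Let $\psi_{ab}=D_aD_b\psi$. Up to terms of lower order, the four components of the formal adjoint $\mathcal L^*\psi$ are
\begin{equation}\label{adjoint}
\begin{gathered}
-\tfrac12\bigl[(3+7c)(\psi_{11}+\psi_{22})+(6+10c)\psi_{33}\bigr],\qquad
-\tfrac12(1+c)\bigl[3(\psi_{11}+\psi_{22})+2\psi_{33}\bigr],\\
\tfrac12(1+c)(\psi_{11}-\psi_{22}),\qquad (1+c)\psi_{12}.
\end{gathered}
\end{equation}
Since $3(6+10c)-2(3+7c)=12+16c\neq0$, these can be solved for $\psi_{11}$, $\psi_{12}$, $\psi_{22}$ and $\psi_{33}$. Among any three indices, either two are equal to $3$ or two belong to $\{1,2\}$. Up to lower order terms, every third derivative of $\psi$ is therefore a derivative of one of these four quantities. It follows that
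\begin{equation}\label{third}
\partial^3\psi=\mathcal P_1\mathcal L^*\psi+\mathcal P_2\psi ,
\end{equation}
where $\mathcal P_i$ is a differential operator of order $i$ with coefficients smooth on $\Ball$.

\paragraph{The range of $\mathcal L$.}
We argue as in the usual proof of Korn's inequality. Three applications of \eqref{necas}, followed by eq.\ \eqref{third}, give
\begin{equation}
\|\psi\|_{-m}\leq\mathrm{const}\,\bigl(\|\mathcal L^*\psi\|_{-m-2}+\|\psi\|_{-m-1}\bigr).
\end{equation}
The inclusion $H^{-m}\subset H^{-m-1}$ is compact. Hence $\mathcal L^*:H^{-m}\to H^{-m-2}$ has closed range and a finite dimensional kernel, which we call $\Ks$. If $\psi\in\Ks$ lies in $H^j$, then $\partial^3\psi\in H^{j-2}$ by eq.\ \eqref{third}, so $\psi\in H^{j+1}$. Thus $\Ks\subset C^\infty(\Ball)$. By the closed range theorem, $\mathcal L$ maps $H^{m+2}_0$ onto the elements of $H^m_0$ orthogonal to $\Ks$.

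Now let $z\in H^m$ be orthogonal to $\Ks$. For $v=(v_1,3v_1,0,0)$ we have $\delta h=6v_1h$, and $\mathcal Lv$ has principal part $-(6+8c)\Delta v_1$. Set $v_1=\partial_nv_1=0$ on the boundary. The boundary conditions $\partial_n^i(\mathcal Lv-z)=0$, $0\leq i<m$, then determine successively $\partial_n^{i+2}v_1\in H^{m-i-1/2}(\partial\Ball)$. By the trace theorem there is a $v_1\in H^{m+2}\cap H^2_0$ with $z-\mathcal Lv\in H^m_0$. Integration by parts shows that $\mathcal Lv$ is orthogonal to $\Ks$. Hence $z-\mathcal Lv$ lies in $\mathcal L(H^{m+2}_0)$, which proves (b).

\paragraph{The space $\Ks$.}
By eq.\ \eqref{third}, the derivatives of order at most two of $\psi\in\Ks$ obey a homogeneous linear system of ordinary differential equations along each ray from the centre. In view of \eqref{adjoint}, $\psi$ is therefore determined by the six numbers $\psi$, $D_a\psi$, $\psi_{13}$ and $\psi_{23}$ at the centre. In the flat case \eqref{adjoint} has no lower order terms, and the six functions listed in (d) are solutions. This proves (d).

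Finally, let $X_0$ be symmetric. The class of variations \eqref{class} does not depend on the choice of $e_1$ and $e_2$, so the group acts on $\Ks$. An invariant function orthogonal to the invariant part of $\Ks$ is orthogonal to all of $\Ks$, and the solutions found in (a) and (b) can be averaged over the group. At the centre $e_3$ points along the axis, so an invariant $\psi$ has $D_1\psi=D_2\psi=\psi_{13}=\psi_{23}=0$ there. For the equatorial group $D_3\psi$ vanishes there too, and only $\psi(0)$ remains. This proves (c).

\begin{thebibliography}{99}

\bibitem{hernandez} W.~C. Hernandez, Phys.\ Rev.\ \textbf{159}, 1070 (1967).

\bibitem{hph} J.~L. Hern\'andez-Pastora and L.~Herrera, Phys.\ Rev.\ D \textbf{95}, 024003 (2017), arXiv:1701.02098.

\bibitem{dlci} V.~de la Cruz and W.~Israel, Phys.\ Rev.\ \textbf{170}, 1187 (1968).

\bibitem{magli} G.~Magli, J.\ Math.\ Phys.\ \textbf{36}, 5877 (1995).

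\bibitem{mmr} J.~Mart\'{\i}n, A.~Molina and E.~Ruiz, \emph{Can rigidly rotating polytropes be sources of the Kerr metric?}, arXiv:0709.1119.

\bibitem{cq} B.~Carter and H.~Quintana, Proc.\ Roy.\ Soc.\ Lond.\ A \textbf{331}, 57 (1972).

\bibitem{ksI} M.~Karlovini and L.~Samuelsson, Class.\ Quantum Grav.\ \textbf{20}, 3613 (2003), arXiv:gr-qc/0211026.

\bibitem{ksIII} M.~Karlovini and L.~Samuelsson, Class.\ Quantum Grav.\ \textbf{21}, 4531 (2004), arXiv:gr-qc/0401115.

\bibitem{anpr} A.~Alho, J.~Nat\'ario, P.~Pani and G.~Raposo, \emph{Compactness bounds in General Relativity}, arXiv:2202.00043.

\bibitem{abs} L.~Andersson, R.~Beig and B.~G. Schmidt, Commun.\ Pure Appl.\ Math.\ \textbf{63}, 559 (2010), arXiv:0811.0932.

\bibitem{bs} R.~Beig and W.~Simon, Gen.\ Rel.\ Grav.\ \textbf{12}, 1003 (1980).

\bibitem{corvino} J.~Corvino, Commun.\ Math.\ Phys.\ \textbf{214}, 137 (2000).

\bibitem{cs} J.~Corvino and R.~M. Schoen, J.\ Diff.\ Geom.\ \textbf{73}, 185 (2006), arXiv:gr-qc/0301071.

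\bibitem{cd} P.~T. Chru\'sciel and E.~Delay, M\'em.\ Soc.\ Math.\ France \textbf{94} (2003).

\bibitem{exact} H.~Stephani, D.~Kramer, M.~MacCallum, C.~Hoenselaers and E.~Herlt, \emph{Exact Solutions of Einstein's Field Equations}, 2nd ed.\ (Cambridge University Press, 2003).

\bibitem{hartle} J.~B. Hartle, Astrophys.\ J.\ \textbf{150}, 1005 (1967).

\bibitem{chandra} S.~Chandrasekhar, \emph{An Introduction to the Study of Stellar Structure} (University of Chicago Press, 1939), chapter IV.

\bibitem{hw} R.~O. Hansen and J.~Winicour, J.\ Math.\ Phys.\ \textbf{16}, 804 (1975).

\bibitem{st} Y.~Shi and L.-F. Tam, J.\ Diff.\ Geom.\ \textbf{62}, 79 (2002).

\bibitem{andreasson} H.~Andr\'easson, J.\ Diff.\ Eq.\ \textbf{245}, 2243 (2008), arXiv:gr-qc/0702137.

\bibitem{ag} C.~Amrouche and V.~Girault, Czech.\ Math.\ J.\ \textbf{44}, 109 (1994).

\end{thebibliography}

\end{document}
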